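\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}

\newenvironment{pf}
      {\medskip\noindent{\bf Proof.}\hspace{1mm}}
      {\hfill$\Box$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the density of directed triangles\\ and the hypergraph jump problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vspace{-4em}

\begin{abstract}
We prove that for some $\delta>0$, every number in $[1/4-\delta,1/4]$ is the Tur\'an density of a family of $3$-uniform hypergraphs. In particular, $3$-graphs have non-jumps below $1/4$. This disproves a conjecture of Liu and Mubayi that $4/9$ is the smallest non-jump. Our hypergraphs consist of the directed triangles of an iterated blow-up of a tournament, in which one arc is reversed between consecutive levels. We also show that an interval of Tur\'an densities ends exactly at $\pi(K_4^-)$, and discuss related problems.
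\end{abstract}

\section{Introduction}

A basic question in extremal combinatorics asks which numbers can be the answer to a density problem. For a family $\mathcal F$ of $r$-uniform hypergraphs ($r$-graphs), the \textit{Tur\'an density} $\pi(\mathcal F)$ is the limit, as $n\to\infty$, of the largest edge density of an $n$-vertex $r$-graph containing no member of $\mathcal F$. Let $\Pi^{(r)}$ be the set of these numbers, where $\mathcal F$ may be infinite. For a family $\mathcal F$ of oriented graphs, we define $\pi_{\vec C_3}(\mathcal F)$ in the same way, counting directed triangles instead of edges. See \cite{keevash} for background.

A number $\alpha\in[0,1)$ is a \textit{jump} for $r$-graphs if there is $c>0$ such that, for all $\eta>0$ and $m\ge r$, every sufficiently large $r$-graph of density at least $\alpha+\eta$ has an $m$-vertex subgraph of density at least $\alpha+c$. For graphs every number is a jump, by the Erd\H os--Stone theorem. Erd\H os \cite{erdos} showed that all numbers in $[0,2/9)$ are jumps for $3$-graphs. His conjecture that hypergraphs always jump was disproved by Frankl and R\"odl \cite{fr}, and the main problem since then has been to find where the non-jumps begin. In particular, Erd\H os asked whether $2/9$ is a jump.

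For $3$-graphs, Frankl, Peng, R\"odl and Talbot \cite{fprt} found the non-jump $5/9$. This was lowered to $12/25$ by Yan and Peng \cite{yp}, to about $0.455$ by Shaw \cite{shaw}, and to $4/9$ by Liu and Mubayi \cite{lm}. On the other side, Baber and Talbot \cite{bt} used flag algebras to prove that all numbers in $[0.2299,0.2316)$ and in $[0.2871,8/27)$ are jumps. Pikhurko \cite{pikhurko} showed that $\Pi^{(3)}$ is uncountable, and Liu and Pikhurko \cite{lp} showed that it contains an interval ending at $1$. The value $4/9$ is the largest density of the triples with two vertices in one part and one in another, and it is a natural limit for constructions of the Frankl--R\"odl type. Liu and Mubayi proposed that it is the true threshold.

\begin{conjecture}\label{conj}
Every number in $[0,4/9)$ is a jump for $3$-graphs.
\end{conjecture}

We approach this problem through iterated blow-ups of digraphs. Falgas-Ravry and Vaughan \cite{fv} and Huang \cite{huang} proved that such constructions maximize the induced density of directed stars. For three vertices the maximum is $2\sqrt3-3$, which was later shown to be the Tur\'an density of long tight cycles of length not divisible by $3$ \cite{klp}. Directed triangles behave differently: their maximum density $1/4$ is attained both by iterated blow-ups and by random tournaments \cite{huang,sperfeld}. This flexibility allows us to disprove Conjecture \ref{conj} by a wide margin.

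\begin{theorem}\label{main}
There is $\delta>0$ such that $[1/4-\delta,1/4]\subseteq\Pi^{(3)}$, and no number in $[1/4-\delta,1/4)$ is a jump for $3$-graphs. Moreover, every number in $[1/4-\delta,1/4]$ equals $\pi_{\vec C_3}(\mathcal F)$ for some family $\mathcal F$ of oriented graphs.
\end{theorem}

Thus the infimum of the non-jumps lies in $[2/9,1/4)$. Together with \cite{bt}, the theorem also shows that the jumps do not form an initial segment of $[0,1)$.

The same phenomenon occurs just below many Tur\'an densities whose values are unknown. Call a $3$-graph without isolated vertices \textit{tightly connected} if any two of its edges are joined by a sequence of edges in which consecutive ones share two vertices.

\begin{theorem}\label{tight}
There is $\delta'>0$ with the following property. If $\mathcal F$ is a finite family of tightly connected $3$-graphs and $\pi=\pi(\mathcal F)\ge1/4$, then $[\pi-\delta',\pi]\subseteq\Pi^{(3)}$, and no number in $[\pi-\delta',\pi)$ is a jump.
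\end{theorem}

For example, let $K_4^-$ be the $3$-graph with four vertices and three edges. It is known that $2/7\le\pi(K_4^-)\le0.2871$ and that every number in $[\pi(K_4^-),8/27)$ is a jump \cite{bt,ff}. So $\pi(K_4^-)$ is the exact point where an interval of non-jumps meets an interval of jumps.

Here is the idea of the proof. As in \cite{pikhurko}, we make one choice at each level of a recursive construction, and we want these choices to act as the digits of its density. In an ordinary iterated blow-up this fails, because an optimal weighting can skip levels at no cost and move to a better string of digits. We therefore reverse one arc between each pair of consecutive levels. This creates a small surplus of directed triangles, which is available only when both levels are used. If the digits have a still smaller effect, no level is skipped. Since we stay within tournaments, a sum-of-squares identity controls all other weightings.

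We prove Theorem \ref{main} in Section \ref{sec_main} and deduce Theorem \ref{tight} in Section \ref{sec_tight}. The last section treats higher uniformities and lists some open problems.

\section{Main proof}\label{sec_main}

A \textit{weighting} $w$ assigns a nonnegative number to each vertex, and $|w|$ is the total weight. The \textit{Lagrangian} of a $3$-graph $G$ is
$$\lambda(G)=\max_{|w|=1}\ 6\sum_{xyz\in E(G)}w_xw_yw_z.$$
Suitable blow-ups of $G$ have density tending to $\lambda(G)$. Every subgraph of a blow-up of $G$ has Lagrangian at most $\lambda(G)$, and so has at most $\lambda(G)m^3/6$ edges if it has $m$ vertices. The Lagrangian of an oriented graph is that of the $3$-graph formed by its directed triangles.

\begin{lemma}\label{dense}
If the Lagrangians of $3$-graphs are dense in $[p,q]$, then $(p,q]\subseteq\Pi^{(3)}$ and no number in $[p,q)$ is a jump. If the Lagrangians of tournaments are dense in $[p,q]$, then every number in $(p,q]$ also has the form $\pi_{\vec C_3}(\mathcal F)$.
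\end{lemma}

\begin{pf}
For $\alpha\in(p,q]$, forbid all $3$-graphs with Lagrangian greater than $\alpha$. The Tur\'an density of this family is at most $\alpha$, and blow-ups of $3$-graphs with Lagrangian just below $\alpha$ show equality. The same argument applies to oriented graphs. For $\alpha\in[p,q)$ and $c>0$, take $G$ with $\alpha<\lambda(G)<\alpha+c$. It has blow-ups of density tending to $\lambda(G)$, while for large $m$ all their $m$-vertex subgraphs have density less than $\alpha+c$.
\end{pf}

In a weighted tournament, the \textit{imbalance} of a vertex $v$ is
$$\iota_v=\sum_{v\to y}w_y-\sum_{y\to v}w_y.$$
Clearly $\sum_vw_v\iota_v=0$. Comparing coefficients gives the weighted form of the formula of Kendall and Babington Smith \cite{kbs}:
\begin{equation}\label{kendall}
24\sum_{xyz\text{ a directed triangle}}w_xw_yw_z=|w|^3-\sum_vw_v^3-3\sum_vw_v\iota_v^2.
\end{equation}
We allow each vertex $v$ of a tournament $T$ to have a \textit{cost} $\gamma_v\ge0$, equal to $1$ unless stated otherwise, and put
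$$\Phi_T(w)=\sum_v\gamma_vw_v^3+3\sum_vw_v\iota_v^2,\qquad \phi(T)=\min_{|w|=1}\Phi_T(w).$$
With unit costs, \eqref{kendall} says that $\phi(T)=1-4\lambda(T)$. Let $\mathcal D$ be the closure of the set of the numbers $1-4\lambda(T)$ over all tournaments $T$. Our aim is to show that $\mathcal D$ contains all sufficiently small nonnegative numbers.

Suppose that $T'$ is obtained by substituting a tournament $T_v$ for each vertex $v$ of $T$. Let $x_v$ be the total weight of $T_v$, and let $\iota_v(x)$ be the imbalance of $v$ in $T$ under $x$. The imbalance in $T'$ of a vertex of $T_v$ is $\iota_v(x)$ plus its imbalance within $T_v$. The latter has weighted sum zero over $T_v$, so
\begin{equation}\label{subst}
\Phi_{T'}(w)=\sum_v\Phi_{T_v}(w)+3\sum_vx_v\iota_v(x)^2.
\end{equation}
Thus substituting $T_v$ has the same effect on $\phi$ as giving $v$ the cost $\phi(T_v)$. Since $\phi$ is continuous in the costs,
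\begin{equation}\label{closed}
\phi(T)\in\mathcal D\quad\text{whenever all costs of $T$ lie in $\mathcal D$.}
\end{equation}
We will often use that a regular tournament on $M$ vertices with all costs equal to $\gamma>0$ has $\phi=\gamma/M^2$, and that the uniform weighting is its only minimizer. Regular tournaments exist for every odd $M$.

From now on $N$ is a sufficiently large odd integer, $\eps=1/N$ and $J=1000$. All constants in $O(\cdot)$ are absolute. The first step is to find values in $\mathcal D$ that can serve as digits. They come from the recursion that governs the directed star in \cite{fv,huang}.

\begin{lemma}\label{digits}
There are $\tau>0$ and $g_0<g_1<\dots<g_{2J}$ in $\mathcal D$ such that $g_0=\eps^2+O(\eps^3)$, $g_{2J}-g_0\le\eps^4$, and $|g_d-g_0-d\tau|\le\tau/4$ for all $d$.
\end{lemma}

\begin{pf}
Let $T_0$ be a single vertex, and obtain $T_{k+1}$ by substituting $T_k$ for one vertex of a directed triangle. Then
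$$\lambda(T_{k+1})=\max_{0\le x\le1}\left(\tfrac32x(1-x)^2+\lambda(T_k)x^3\right).$$
Let $\lambda^*=\max_{0\le x<1}\frac{3x(1-x)^2}{2(1-x^3)}=\sqrt3-\frac32$, attained at $x_*\in(0,1)$. By induction,
$$0<\lambda^*-\lambda(T_{k+1})\le x_*^3\big(\lambda^*-\lambda(T_k)\big).$$
Hence $\mathcal D$ contains $\beta=1-4\lambda^*>0$, and it contains $\beta+\eta$ for arbitrarily small $\eta>0$.

Take a regular tournament on $M=\sqrt\beta N+O(1)$ vertices. Give $d$ of its vertices the cost $\beta+\eta$ and the others the cost $\beta$, and let $g_d\in\mathcal D$ be the resulting value of $\phi$. As $\eta\to0$ the minimizers tend to the uniform weighting, so $g_d=\beta/M^2+(d+o(1))\eta/M^3$. It remains to take $\eta$ small enough and set $\tau=\eta/M^3$.
\end{pf}

Each level of our construction is modelled on the tournament $P$ on $\mathbb Z_5$ with arcs $j\to j+1$ and $j\to j+2$. For a weighting $x=(x_0,\dots,x_4)$ of $P$, let
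$$Q(x)=3\sum_{j=0}^4x_j\iota_j(x)^2,\qquad h(x)=\sum_{j=1}^4x_j^3-\frac{|x|^3-x_0^3}{31}.$$
Call a nonzero $x$ \textit{balanced} if $0.19|x|\le x_j\le0.21|x|$ for all $j$, and \textit{thin} if $x_0\ge0.99|x|$.

\begin{lemma}\label{five}
There is an absolute constant $\kappa>0$ such that the following hold whenever $|x|=1$.
\begin{enumerate}[(i)]
\item If $x$ is balanced, then $h(x)$ and all the $\iota_j(x)$ are $O(\sqrt{Q(x)})$.
\item If $x$ is thin, then $Q(x)\ge2(1-x_0)$ and $h(x)\ge-Q(x)$.
\item If $x$ is neither balanced nor thin, then $\max\{Q(x),h(x)\}\ge\kappa$.
\item In all cases, $\max\{Q(x),x_1,|\iota_1(x)|\}\ge\kappa$.
\end{enumerate}
\end{lemma}

\begin{pf}
For balanced $x$ the bound on $\iota_j$ is immediate. Since $\iota_j+\iota_{j+2}=x_{j+2}-x_j$, we also get $x_j=1/5+O(\sqrt Q)$. As $h$ vanishes at the uniform weighting, (i) follows. For thin $x$ we have $|\iota_j|\ge0.98$ for $j\ne0$ and $h\ge-\frac3{31}(1-x_0)$, which gives (ii).

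Next we find the zeros of $Q$. The support of a zero cannot be an arc or a transitive triangle, because its source would have positive imbalance. It cannot have four vertices either: by symmetry we may assume $x_0=0$, and then $\iota_2-\iota_3=x_2+x_3>0$. So every zero is uniform on one vertex, on a directed triangle, or on all of $P$. Apart from $(1,0,0,0,0)$ and $(\frac15,\dots,\frac15)$, these satisfy $h\ge\frac2{27}-\frac1{31}>0$, and (iii) follows by compactness. At each zero, a vertex outside the support has nonzero imbalance, since the support consists of an odd number of equal weights. Compactness now gives (iv).
\end{pf}

We now describe the construction. Fix $n\ge N+3$ and digits $d_2,\dots,d_n\in\{J,\dots,2J\}$. Put $\gamma_1=g_0$ and $\gamma_i=g_{d_i}$ for $i\ge2$. For $1\le i\le n$, \textit{level} $i$ consists of four blocks:
\begin{itemize}
\item $A_i$, a regular tournament on $N$ vertices, one of which is called $y_i$;
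\item $B_i$, a regular tournament on $N$ vertices with an arc $u_i\to v_i$ substituted for one of its vertices;
\item $C_i$ and $C_i'$, each a single vertex of cost $\gamma_i$.
\end{itemize}
Let $R^0_{n+1}$ be empty, and obtain $R_i^0$ by substituting $R^0_{i+1},A_i,C_i,C_i',B_i$ for the vertices $0,1,2,3,4$ of $P$. For $i\le k<n$, the tournament $R_i^0$ contains the arc $u_k\to y_{k+1}$. Let $R_i$ be the result of reversing all these arcs, and call their ends \textit{marked}. By \eqref{closed}, $\phi(R_1)\in\mathcal D$.

Given a weighting, let $a_i,b_i,c_i,c_i'$ be the weights of the blocks at level $i$, and let $t_i$ be the total weight of levels $i,\dots,n$. Write
$$x^i=(t_{i+1},a_i,c_i,c_i',b_i),\qquad s_i=c_i^3+c_i'^{\,3}.$$
Thus $|x^i|=t_i$ and $t_{n+1}=0$. We call the sequence $(x^i)$ the \textit{profile} of the weighting, and we first reduce the problem to one about profiles.

Let $p$ and $q$ be the weights of $u=u_k$ and $y=y_{k+1}$, and let $\iota_u^0,\iota_y^0$ be their imbalances in $R_k^0$. Earlier levels do not affect the difference $\iota_u^0-\iota_y^0$. Reversing $u\to y$ lowers the imbalance of $u$ by $2q$ and raises that of $y$ by $2p$. So it lowers $\Phi$ by
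$$\Lambda_k=12pq\,(\iota_u^0-\iota_y^0-p-q)=12pq\,(\iota_u^B-\iota_y^A+m_k-p-q),$$
where $\iota_u^B$ and $\iota_y^A$ are the imbalances within $B_k$ and $A_{k+1}$, and
$$m_k=\iota_4(x^k)-\iota_0(x^k)-\iota_1(x^{k+1}).$$
The reversed arcs are disjoint, so their effects add. A single arc has $\Phi(w)=|w|^3$, and therefore $\phi(A_k)=\phi(B_k)=\eps^2$. Define the \textit{reward}
\begin{equation}\label{reward}
\rho_k=\max\Big(\Lambda_k-\big(\Phi_{B_k}-\eps^2b_k^3\big)-\big(\Phi_{A_{k+1}}-\eps^2a_{k+1}^3\big)\Big),
\end{equation}
where the maximum is over weightings of $B_k$ and $A_{k+1}$ with totals $b_k$ and $a_{k+1}$. This is a fixed function of $(b_k,a_{k+1},m_k)$, homogeneous of degree three. Set $\rho_0=\rho_n=0$. Each block meets at most one reversed arc. Hence, by \eqref{subst}, the minimum of $\Phi_{R_i}$ over weightings with a given profile is
\begin{equation}\label{F}
F_i=\sum_{k=i}^n\Big(Q(x^k)+\eps^2(a_k^3+b_k^3)+\gamma_ks_k-\rho_k\Big).
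\end{equation}
In particular $F_i\ge0$.

\begin{lemma}\label{rho}
Let $1\le k<n$, and let $p,q$ be the weights of $u_k,y_{k+1}$ in any maximizer of \eqref{reward}. Then
\begin{enumerate}[(i)]
\item $0\le\rho_k\le24t_kpq$;
\item $\rho_k\le12pq|m_k|+2\eps^3b_k^3$;
\item $\rho_k\ge3\eps^2a_{k+1}b_k\,(\eps b_k/2-\eps a_{k+1}+m_k)$.
\end{enumerate}
\end{lemma}

\begin{pf}
Weight the two underlying regular tournaments uniformly. However the weight $\eps b_k$ is divided between $u_k$ and $v_k$, both subtracted terms in \eqref{reward} vanish. Giving $u_k$ weight $0$ shows that $\rho_k\ge0$. Giving it weight $\eps b_k/4$ makes $\iota_u^B=3\eps b_k/4$ and yields (iii). The subtracted terms are always nonnegative, so at a maximizer $\rho_k\le\Lambda_k\le24t_kpq$.

For (ii), note that $\Phi_{B_k}+\Phi_{A_{k+1}}-\Lambda_k+12pqm_k$ is obtained from $\Phi_{B_k}+\Phi_{A_{k+1}}$ by replacing $\iota_u^B$ with $\iota_u^B-2q$ and $\iota_y^A$ with $\iota_y^A+2p$. It is therefore at least the sum of the cubes of the weights in the two blocks. This sum is at least $b_k^3/(N+1)^2+a_{k+1}^3/N^2$, and (ii) follows.
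\end{pf}

If every $x^k$ were uniform and the levels went on forever, $F_i$ would be about $\eps^2t_i^3/31$. Call level $i$ of a profile \textit{efficient} if $t_i>0$ and
$$F_i\le\left(\frac{\eps^2}{31}+\eps^{9/4}\right)t_i^3.$$

\begin{lemma}\label{efficient}
Suppose that level $i$ is efficient, and let $j\ge i$ be the least index for which $x^j$ is not thin. Then $\sum_{k\ge i}Q(x^k)=O(\eps^{9/4}t_i^3)$, the vector $x^j$ is balanced, and $t_j\ge(1-O(\eps^2))t_i$.
\end{lemma}

\begin{pf}
The index $j$ exists because $t_{n+1}=0$. By scaling assume that $t_i=1$, and take a weighting $w$ of $R_i$ attaining $F_i$. Let $Z$ be the set of marked vertices, and let $\iota$ and $\iota^0$ denote imbalances in $R_i$ and $R_i^0$. Using \eqref{subst}, and then the inequalities $(\xi+\zeta)^2\le2\xi^2+2\zeta^2$ and $pq^2+p^2q\le p^3+q^3$, we get
$$\sum_{k\ge i}Q(x^k)\le3\sum_vw_v(\iota_v^0)^2\le6\sum_vw_v\iota_v^2+24\sum_{v\in Z}w_v^3.$$
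Consequently
$$F_i\ge\frac1{48}\sum_{k\ge i}Q(x^k)+\sum_v\gamma_vw_v^3-\frac12\sum_{v\in Z}w_v^3.$$
Each block $A_k$ or $B_k$ has at most $N+1$ vertices, at most one of which is marked. By H\"older's inequality, such a block of weight $z$ contributes at least $z^3/(N+2)^2$ to the last two sums. Also $\gamma_k=\eps^2+O(\eps^3)$. The cubes of all the block weights add up to at most $1$, and by telescoping they add up to $\frac1{31}+\sum_{k\ge i}h(x^k)$. Thus
$$F_i\ge\frac{\eps^2}{31}-O(\eps^3)+\frac1{96}\sum_{k\ge i}Q(x^k)+\sum_{k\ge i}\left(\frac{Q(x^k)}{96}+\eps^2h(x^k)\right).$$
By Lemma \ref{five}, the $k$th term of the last sum is at least $-O(\eps^4t_k^3)$ if $x^k$ is balanced, at least $0$ if it is thin, and at least $\kappa\eps^2t_k^3$ otherwise. The sum of $t_k^3$ over the balanced levels is $O(1)$, because $t_{k+1}\le0.21t_k$ at each of them.

Efficiency now gives the bound on $\sum Q(x^k)$. It also gives $t_k^3=O(\eps^{1/4})$ whenever $x^k$ is neither thin nor balanced. For $i\le k<j$, Lemma \ref{five}(ii) shows that
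\begin{equation}\label{thin}
Q(x^k)\ge2t_k^2(t_k-t_{k+1})\ge\tfrac23(t_k^3-t_{k+1}^3).
\end{equation}
Summing, we obtain $1-t_j^3=O(\eps^{9/4})$. In particular $x^j$ must be balanced.
\end{pf}

The next lemma is the key step. It shows that an optimal weighting does not skip levels, whatever the digits are. Note that $N$ does not depend on $n$.

\begin{lemma}\label{noskip}
In every profile that minimizes $F_1$ subject to $t_1=1$, the vectors $x^1,\dots,x^{n-N}$ are balanced.
\end{lemma}

\begin{pf}
We show by induction on $i\le n-N$ that level $i$ is efficient and $x^i$ is balanced. Assume that $i=1$ or that both statements hold for $i-1$. Rescale the whole profile so that $t_i=1$; if $i>1$, then $t_{i-1}=O(1)$. Replacing $x^i,\dots,x^n$ by any other profile of total weight $1$ affects only the part $F_i-\rho_{i-1}$ of \eqref{F}. So our profile minimizes this quantity.

We first prove efficiency. Compare with the profile that is uniform at levels $i,\dots,n-1$ and puts the remaining weight on $A_n$. For it, every $Q(x^k)$ with $k\ge i$ vanishes. Rewards are nonnegative and $n-i\ge N$, so
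\begin{equation}\label{compare}
F_i-\rho_{i-1}\le\big(\eps^2+O(\eps^3)\big)\left(\frac1{31}+125^{-N}\right)=\frac{\eps^2}{31}+O(\eps^3).
\end{equation}
For $i=1$ this is enough. Hence in all cases level $i'=\max\{i-1,1\}$ is efficient. A weighting attaining $F_{i'}=O(\eps^2)$ maximizes \eqref{reward} for each $i'\le k<n$. Its marked vertices have cost $1$, and so have weight $O(\eps^{2/3})$. Lemma \ref{rho}(i) gives
\begin{equation}\label{small}
\rho_k\le O(\eps^{2/3})\min\{b_k,a_{k+1}\}\qquad(i'\le k<n).
\end{equation}
Now let $i>1$. By Lemma \ref{efficient}, both $Q(x^{i-1})$ and $Q(x^i)$ are $O(\eps^2)$. Since $3a_i\iota_1(x^i)^2\le Q(x^i)$, Lemma \ref{five}(iv) shows that $a_i=O(\eps^2)$ or $\iota_1(x^i)=O(\eps)$. In the first case $\rho_{i-1}=O(\eps^{8/3})$ by \eqref{small}. In the second case $m_{i-1}=O(\eps)$, because $x^{i-1}$ is balanced, and Lemma \ref{rho}(ii) gives $\rho_{i-1}=O(\eps^{7/3})$. As $7/3>9/4$, it follows from \eqref{compare} that level $i$ is efficient.

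Let $j$ be as in Lemma \ref{efficient}. It remains to show that $j=i$. Suppose that $j>i$, and let $\mu=1-t_j=O(\eps^2)$ be the weight of levels $i,\dots,j-1$, possibly zero. By \eqref{thin} and \eqref{small},
$$\sum_{k=i}^{j-1}Q(x^k)\ge\mu,\qquad \sum_{k=i-1}^{j-1}\rho_k\le O(\eps^{2/3})(a_i+b_i+\dots+b_{j-1})\le\frac\mu2.$$
Hence $F_i-\rho_{i-1}\ge F_j+\mu/2$. In particular $F_j=O(\eps^2)$, so $(t_j^{-3}-1)F_j\le\mu/2$ and
\begin{equation}\label{gap}
F_i-\rho_{i-1}\ge t_j^{-3}F_j.
\end{equation}

We now close the gap. Define $\tilde x^{i+l}=x^{j+l}/t_j$ for $0\le l\le n-j$, give all later levels weight zero, and keep the levels before $i$. The levels differ only in the costs $\gamma_k$, and a reward vanishes when one of its two blocks has weight zero. Therefore
$$\tilde F_i=t_j^{-3}F_j+E,\qquad\text{where}\quad E=t_j^{-3}\sum_{l=0}^{n-j}(\gamma_{i+l}-\gamma_{j+l})s_{j+l}.$$
By minimality and \eqref{gap}, the new reward satisfies
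\begin{equation}\label{contr}
\tilde\rho_{i-1}\le E.
\end{equation}

Suppose that $i>1$. Lemma \ref{digits} gives $E\le\eps^4$. The vectors $x^{i-1}$ and $\tilde x^i$ are balanced, so $b_{i-1}\ge19/21$ and $0.19\le\tilde a_i\le0.21$. Both have $Q=O(\eps^{9/4})$ by Lemma \ref{efficient}, so $\tilde m_{i-1}=O(\eps^{9/8})$ by Lemma \ref{five}(i). Lemma \ref{rho}(iii) now gives $\tilde\rho_{i-1}\ge\eps^3/10$, contradicting \eqref{contr}.

Suppose that $i=1$. Here we use that the first level is cheaper than all the others. We have $\gamma_1-\gamma_j\le-(J-1)\tau$, while $\gamma_{1+l}-\gamma_{j+l}\le(J+1)\tau$ for $l\ge1$. Since $x^j$ is balanced and $\sum_{k>j}s_k\le t_{j+1}^3$,
$$E\le-2(J-1)\tau\cdot0.19^3+(J+1)\tau\cdot0.21^3<0=\tilde\rho_0.$$
This again contradicts \eqref{contr}.
\end{pf}

We finish with a covering argument of the kind that Kakeya \cite{kakeya} used for subsums of a series.

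\medskip\noindent{\bf Proof of Theorem \ref{main}.}
Let $f(d_2,\dots,d_n)=\phi(R_1)\in\mathcal D$. This function is nondecreasing in each digit. For a prefix $\sigma=(d_2,\dots,d_i)$, possibly empty, define the interval
$$I_\sigma=\big[f(\sigma,J,\dots,J),\ f(\sigma,2J,\dots,2J)\big].$$
For a fixed profile, the digits enter $F_1$ only through $\sum_k\gamma_ks_k$. This lets us compare two values of $f$ by using an optimal profile for one of them in the other.

Let $2\le i<n-N$, let $\sigma=(d_2,\dots,d_{i-1})$, and let $J\le d<2J$. By Lemma \ref{noskip}, an optimal profile for $(\sigma,d,2J,\dots,2J)$ satisfies
$$s_{i+1}/s_i\ge(0.19^2/0.21)^3>1/200.$$
Using this profile we get
$$f(\sigma,d+1,J,\dots,J)-f(\sigma,d,2J,\dots,2J)\le\tfrac32\tau s_i-(J-1)\tau s_{i+1}<0.$$
So consecutive intervals $I_{\sigma,d}$ overlap, and their union is $I_\sigma$. It follows that $I_\emptyset$ is covered by the intervals of the prefixes that end at level $i=n-N-1$. Each of these has length at most $\eps^4\cdot0.21^{3i}$, as an optimal profile for its left endpoint has $t_{i+1}\le0.21^i$. On the other hand, an optimal profile for the right endpoint of $I_\emptyset$ shows that
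$$|I_\emptyset|\ge(J-1)\tau s_2\ge2(J-1)\tau\cdot0.19^6,$$
which is a positive number independent of $n$.

Keep $N$ and $g_0,\dots,g_{2J}$ fixed, and let $n\to\infty$ along a subsequence on which the endpoints of $I_\emptyset$ converge. The endpoints of all our intervals lie in the closed set $\mathcal D$, so $\mathcal D$ contains an interval $[p,q]$ with $0<p<q$. Applying \eqref{closed} to regular tournaments gives $[p/M^2,q/M^2]\subseteq\mathcal D$ for every odd $M$. For large $M$ consecutive intervals of this form overlap, and hence $\mathcal D$ contains all sufficiently small nonnegative numbers. In other words, the Lagrangians of tournaments are dense in $[1/4-2\delta,1/4]$ for some $\delta>0$. Lemma \ref{dense} completes the proof.
\hfill$\Box$

\section{Tightly connected hypergraphs}\label{sec_tight}

The interval found above can be carried to higher densities by substitution. Let $\mathcal L$ be the closure of the set of Lagrangians of $3$-graphs. We have shown that $[1/4-\delta,1/4]\subseteq\mathcal L$. For a $3$-graph $H$ and $t\ge0$, put
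$$\lambda(H;t)=\max_{|w|=1}\Big(6\sum_{xyz\in E(H)}w_xw_yw_z+t\sum_vw_v^3\Big).$$
If $H[G]$ denotes the blow-up of $H$ with a copy of $G$ placed in every part, then $\lambda(H[G])=\lambda(H;\lambda(G))$. As $\lambda(H;t)$ is continuous in $t$, it lies in $\mathcal L$ whenever $t$ does.

\medskip\noindent{\bf Proof of Theorem \ref{tight}.}
Call $H$ \textit{admissible} if no blow-up of $H$ contains a member of $\mathcal F$. By supersaturation, $\pi$ is the supremum of $\lambda(H)$ over admissible $H$; see \cite{keevash}. In a blow-up of $H[G]$, an edge that comes from a copy of $G$ can share two vertices only with edges that come from the same copy. The members of $\mathcal F$ are tightly connected, so $H[G]$ is admissible if $H$ and $G$ are. Letting $\lambda(G)\to\pi$, we obtain
\begin{equation}\label{iter}
\lambda(H;\pi)\le\pi\qquad\text{for every admissible }H.
\end{equation}

Suppose that $1/4<\alpha<\pi$ and $\alpha\notin\mathcal L$. Choose an admissible $H$ with $\lambda(H;1/4)>\alpha$ and with as few edges as possible. It has at least one edge. Deleting isolated vertices does not change $\lambda(H;1/4)$, so we may assume that there are none. By the intermediate value theorem, $\lambda(H;1/4-\delta)>\alpha$ as well. Let $w$ attain this last maximum, and put $S=\sum_vw_v^3$.

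For every edge $xyz$, minimality gives $\lambda(H-xyz;1/4)\le\alpha$. Evaluating at $w$, we find that $6w_xw_yw_z>\delta S$. Let $H$ have $m$ vertices, and apply this to an edge through a vertex of minimum weight. Since $S\ge mw_{\min}^3$ and $S\ge w_{\max}^3$,
$$\delta S<6w_{\min}w_{\max}^2\le6m^{-1/3}S.$$
Thus $m<(6/\delta)^3$, and $S\ge m^{-2}>(\delta/6)^6$. Now \eqref{iter} and $\pi\ge1/4$ give
$$\pi\ge\lambda(H;1/4-\delta)+\delta S>\alpha+\delta(\delta/6)^6.$$

Set $2\delta'=\delta(\delta/6)^6$. We have shown that every number in $[\pi-2\delta',\pi)$ exceeding $1/4$ lies in $\mathcal L$. The other numbers in this interval lie in $[1/4-\delta,1/4]\subseteq\mathcal L$. The theorem follows from Lemma \ref{dense}.
\hfill$\Box$

\section{Concluding remarks}
\begin{list}{\labelitemi}{\leftmargin=1em}
\item Non-jumps lift to higher uniformity, as observed by Peng \cite{peng}. Adding the same $r-3$ new vertices to every edge of a $3$-graph $G$ gives an $r$-graph whose Lagrangian, normalized by $r!$, is $\frac92\cdot\frac{r!}{r^r}\lambda(G)$. The proof of Lemma \ref{dense} works for all $r$. Hence for every $r\ge3$ there is an interval of Tur\'an densities and non-jumps with right endpoint $\frac98\cdot\frac{r!}{r^r}$. All numbers below $r!/r^r$ are jumps \cite{erdos}, so this locates the start of the non-jumps within a factor of $9/8$.

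\item We have not decided whether $2/9$ is a jump. Our value of $\delta$ is small, and we did not compute it. The construction contains the $3$-graph $\{123,124,125,345\}$, whose Lagrangian exceeds $0.23$, so it cannot reach $2/9$. It would be interesting to know whether there is a non-jump below $0.2299$, and whether $1/4$ itself is a jump.

\item Frankl and F\"uredi's iterated blow-up \cite{ff} is conjectured to give $\pi(K_4^-)=2/7$. By Theorem \ref{tight} and the jumps in $[\pi(K_4^-),8/27)$, this conjecture is equivalent to the statement that every number in $[2/7,8/27)$ is a jump.
\end{list}

\end{document}
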